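# Large distances and triangles in arbitrary colourings of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every finite colouring of the plane, measurable or not, one colour realizes all sufficiently large distances. This disproves Bukh's conjecture on algebraically independent distances. In every dimension $d\ge2$, the ordinary and measurable chromatic numbers agree for every set of forbidden distances, and we identify the exponential growth rate in Erdős's problem on $k$ forbidden distances. We also show that, for all but countably many non-degenerate triangle shapes, every colouring of the plane with any number of colours contains a monochromatic or rainbow congruent copy.

## 1. Introduction

### Distances

For $D\subset(0,\infty)$, let $\chi_D(\mathbb R^d)\in\mathbb N\cup\{\infty\}$ be the least number of colours in a colouring with no monochromatic pair at a distance in $D$. Let $\chi_D^m(\mathbb R^d)$ be its Lebesgue measurable version. Let $m_D$ be the supremum of the upper densities of measurable subsets of $\mathbb R^d$ avoiding these distances, and write $m_1=m_{\{1\}}$. Put $F_d(k)=\max_{|D|=k}\chi_D(\mathbb R^d)$.

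The best previous results are as follows.

- For $d\ge2$, a measurable set of positive upper density realizes all large distances (Furstenberg–Katznelson–Weiss [12], Bourgain [2]). Thus $\chi_D^m=\infty$ for unbounded $D$.
- For arbitrary planar colourings, $\chi_D=\infty$ was known for special sets, such as the odd integers (Davies [6]) and prime or polynomial distances (Davies–McCarty–Pilipczuk [8]). In the opposite direction, Bukh [3] conjectured that $\chi_D$ stays bounded when $D$ is algebraically independent.
- Erdős [9] asked how $F_d(k)$ grows. The planar bounds recorded in [7] are $ck\sqrt{\log k}\le F_2(k)\le7^k$.
- For $d\ge4$, Davies [7] proved $F_d(k)\ge m_1^{-k}$, and $\chi_D=\chi_D^m$ for finite $D$ with rational squares. He noted that Bukh's conjecture suggests some algebraic hypothesis is necessary.
- For one distance, $\chi=\chi^m$ in dimensions $2$ and $3$ by OpenAI [16] and Koshelev–Kupavskii–Voronov [14].

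We show that no algebraic hypothesis is needed. Write $\operatorname{Dist}(A)$ for the set of distances between distinct points of $A$.

**Theorem 1.** Let $d\ge2$. For every partition $\mathbb R^d=A_1\cup\dots\cup A_k$ there is a Lebesgue measurable partition $\mathbb R^d=B_1\cup\dots\cup B_k$ such that each $\operatorname{Dist}(B_i)$ lies in the interior of $\operatorname{Dist}(A_i)$.

**Theorem 2.** Let $d\ge2$.

(a) $\chi_D(\mathbb R^d)=\chi_D^m(\mathbb R^d)$ for every $D\subset(0,\infty)$.

(b) In every finite colouring of $\mathbb R^d$, one colour realizes all sufficiently large distances. Hence $\chi_D(\mathbb R^d)=\infty$ for every unbounded $D$, and Bukh's conjecture is false.

(c) We have $m_1^{-k}\le F_d(k)\le(m_1^{-1}+o(1))^k$ as $k\to\infty$. Moreover, $\chi_D(\mathbb R^d)\ge m_1^{-k}$ for some algebraically independent $D$ of size $k$.

In the plane, $m_1^{-1}$ lies between $4.04$ and $4.37$ by [1] and [4].

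### Triangles

Erdős, Graham, Montgomery, Rothschild, Spencer and Straus [10] conjectured that every two-colouring of the plane contains a monochromatic congruent copy of every non-equilateral triangle. Gehér, Sagdeev and Tóth [13] asked a stronger question: does every colouring, with any number of colours, contain a copy that is monochromatic or *rainbow* (three different colours)?

For non-degenerate triangles the stronger property is known in $\mathbb R^4$ [11]. In the plane it was known for 36 specific triangles, by Rauch-Müller and Sagdeev [17].

**Theorem 3.** Let $T$ be a non-degenerate triangle with at least one angle not of the form $\pi p/q$ with $p,q$ integers and $q$ odd. Then every colouring of the plane, with any set of colours, contains a monochromatic or rainbow congruent copy of $T$.

This leaves the question of [13] open for countably many non-degenerate shapes and for collinear triples. It is nevertheless enough to deduce the whole two-colour conjecture.

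**Corollary 4.** Every two-colouring of the plane contains a monochromatic congruent copy of every non-equilateral three-point set.

According to [17], a solution of the two-colour conjecture, consisting of a sketch and Lean code, was announced on GitHub on 19 October 2026. I have not seen it, and I claim no priority for Corollary 4.

### Method and external input

We use the method of [14, 16]: average a colouring into an invariant random colouring, and use rigidity to show that its correlations are continuous. Like [14], we rely on the following theorem from OpenAI's preprint. Identify $\mathbb R^2$ with $\mathbb C$.

**Rigidity theorem** ([16, Theorem 2.3]). Let $\nu$ be a Borel probability measure on the compact dual of the discrete additive group $\overline{\mathbb Q}$. Suppose that $\nu$ is invariant under all rotations by algebraic numbers of modulus one, and gives mass zero to the Borel set of characters that are continuous in the Euclidean topology. Then $\nu$ is Haar measure.

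This theorem sees only algebraic distances. Section 2 extends it to all distances by means of a lemma on random subspaces.

## 2. Rigidity at transcendental distances

Throughout, $V\subset\mathbb C$ is a countable algebraically closed field that is closed under complex conjugation. Every countable set of reals lies in such a field. Put $U=\{u\in V:|u|=1\}$.

Every $z\in V$ with $|z|\le2$ is a sum of two elements of $U$. In particular, $U$ generates $V$ additively.

**Lemma 5.** Let $W$ be a random $\mathbb Q$-linear subspace of $V$ such that $uW$ has the same law as $W$ for every $u\in U$. Then almost surely $W=0$ or $W=V$.

*Proof.* Fix $w\in V\setminus\{0\}$ and $u\in U\setminus\{\pm1\}$, and let $P=\mathbb Qw+\mathbb Quw$. For each integer $q\ge2$, put
$$\beta_q=\frac{1-qu}{u-q}=-q+\frac{1-q^2}{u-q}\in U.$$

Suppose that $P\subset W$ but $w/(u-q)\notin W$. Then $\beta_qw\notin W$, whereas $\beta_q(u-q)w\in W$. Hence
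$$\beta_q^{-1}W\cap P=\mathbb Q(u-q)w.$$
The events $\{W\cap P=\mathbb Q(u-q)w\}$ are disjoint for different $q$, so their probabilities are summable. By invariance and Borel–Cantelli, almost surely
$$w,uw\in W\quad\Longrightarrow\quad w/(u-q)\in W\ \text{ for all large }q.\tag{1}$$
By countability, this holds for all $w$ and $u$ simultaneously.

By Poincaré recurrence, almost surely $P\subset W$ implies $u^nP\subset W$ for infinitely many $n\ge1$. For such an $n$, apply (1) to both $w$ and $u^nw$. For all large $q$ we obtain
$$\frac{u^nw-q^nw}{u-q}=\sum_{j=0}^{n-1}q^{n-1-j}u^jw\in W.$$
Inverting a Vandermonde matrix gives $u^jw\in W$ for $0\le j<n$. So almost surely
$$w,uw\in W\quad\Longrightarrow\quad u^jw\in W\ \text{ for all }j\ge0.\tag{2}$$
This is trivially true for $u=\pm1$ as well.

Now fix $w\in V$, $u\in U$ and $N\ge1$, and choose $v\in U$ with $v^{N!}=u$. The events
$$\mathcal A_j=\{v^jw\in W,\ \ v^{j+n}w\notin W\text{ for }1\le n\le N\},\qquad 0\le j\le N,$$
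are disjoint and equally likely. By (2), applied to each $v^n$, the event $\{w\in W,\ uw\notin W\}$ lies in $\mathcal A_0$ up to a null set. Its probability is at most $1/(N+1)$ for every $N$, hence zero.

Thus $W$ is almost surely closed under multiplication by $U$. It is therefore an ideal of the field $V$. ∎

**Proposition 6.** Let $\phi$ be a positive definite, $U$-invariant function on $V$. There is a continuous radial positive definite function $\psi$ on $\mathbb C$ with $\phi=\psi$ on $V\setminus\{0\}$ and $\psi(0)\le\phi(0)$.

*Proof.* By Bochner's theorem, $\phi(z)=\int\xi(z)\,d\nu(\xi)$ for a unique finite positive measure $\nu$ on the dual of the discrete group $V$. By uniqueness, $\nu$ is $U$-invariant. For a character $\xi$, put
$$W(\xi)=\{w\in V:\ z\mapsto\xi(wz)\text{ is continuous on }\overline{\mathbb Q}\}.$$
This is a $\mathbb Q$-subspace, each event $\{w\in W\}$ is Borel, and $W(\xi(u\,\cdot))=u^{-1}W(\xi)$. By Lemma 5, $\nu=\nu_0+\nu_1$, where the invariant measures $\nu_0$ and $\nu_1$ are carried by $\{W=0\}$ and $\{W=V\}$.

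For $w\ne0$, push $\nu_0$ forward under $\xi\mapsto\xi(w\,\cdot)|_{\overline{\mathbb Q}}$. The rigidity theorem shows that the image is a multiple of Haar measure. Hence $\int\xi(w)\,d\nu_0=0$.

Next, the function $h(z)=\|1-\xi(z)\|_{L^2(\nu_1)}$ is subadditive and $U$-invariant. Dominated convergence gives $h(1/n)\to0$. If $|z|\le2/n$, then $z=(u+u')/n$ with $u,u'\in U$, so $h(z)\le2h(1/n)$. Therefore $\int\xi(z)\,d\nu_1$ is uniformly continuous on $V$. Its continuous extension is the required $\psi$. ∎

We call $\psi$ the *continuous part* of $\phi$. Bochner's theorem in polar coordinates gives
$$\psi(z)=\int_{[0,\infty)} J_0(\tau|z|)\,d\eta(\tau)\tag{3}$$
for a positive measure $\eta$ of mass at most $\phi(0)$. In particular, $\psi$ has a limit at infinity.

Any convergent sequence of radii lies, with its limit, in some $V$. So every radial positive definite function on $\mathbb R^d$, $d\ge2$, is continuous away from the origin. Crum [5] proved this for measurable functions.

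## 3. Proof of Theorem 1

Let $D_i=(0,\infty)\setminus\operatorname{Dist}(A_i)$. Choose a countable dense subset $D_i'\subset D_i$, and choose $V$ containing every $D_i'$. Put
$$G=V\times(V\cap\mathbb R)^{d-2}\subset\mathbb R^d.$$

The translations of $G$ and the rotations $(z,t)\mapsto(uz,t)$, $u\in U$, generate a solvable, hence amenable, group. It acts on the nonempty compact space $\Omega$ of $k$-colourings of $G$ in which each colour $i$ avoids $D_i$. Fix an invariant probability measure on $\Omega$.

Let $X_i(x)$ be the indicator that $x$ has colour $i$, and put $\phi_i(x)=\mathbb E X_i(0)X_i(x)$. Then $\phi_i(x)=0$ whenever $|x|\in D_i$.

**Step 1: correlations are small near forbidden vectors.** Call $v=(z_0,t_0)\in\mathbb R^d$ *$i$-forbidden* if $z_0\ne0$ and $|v|\in D_i'$. We claim that for such $v$,
$$\phi_i(x)\to0\quad\text{as }x\to v,\ x\in G.\tag{4}$$

Drop the index $i$, and let $\psi$ be the continuous part of $\phi(\cdot,0)$. Invariance gives $\phi(z,-t)=\phi(-z,t)=\phi(z,t)$. For fixed $t$, the fields $z\mapsto X(z,0)\pm X(z,t)$ therefore have correlation functions $2\phi(z,0)\pm2\phi(z,t)$.

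Their continuous parts satisfy $\psi^++\psi^-=4\psi$. Positive definiteness gives
$$|\psi^\pm(z)-\psi^\pm(z')|^2\le2\psi^\pm(0)\bigl(\psi^\pm(0)-\psi^\pm(z-z')\bigr)\le32\bigl(\psi(0)-\psi(z-z')\bigr).$$
Thus, for nonzero $z,z'\in V$ and uniformly in $t$,
$$|\phi(z,t)-\phi(z',t)|^2\le8\bigl(\psi(0)-\psi(z-z')\bigr).$$

Now use the sphere deformation of [14]. For $(z,t)\in G$ near $v$, put $z'=z\sqrt{|v|^2-|t|^2}/|z|\in V$. Then $|(z',t)|=|v|$, so $\phi(z',t)=0$. Also $z-z'\to0$ as $(z,t)\to v$. This proves (4).

**Step 2: a measurable sample.** Let $[x]_n=\lfloor nx\rfloor/n$, coordinatewise. Along a subsequence, the functions $X_i([x]_n)$ converge weak-* in $L^\infty(\mathbb R^d\times\Omega)$ to functions $p_i\ge0$ with $\sum_i p_i=1$.

Let $p_i^\varepsilon(x)$ be the average of $p_i$ over the ball $B(x,\varepsilon)$. It is the weak limit in $L^2(\Omega)$ of the corresponding averages of $X_i([\cdot]_n)$. Passing to the limit in one factor and then in the other gives
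$$\mathbb E\,p_i^\varepsilon(x)p_i^\varepsilon(x+v)\le\sup\{\phi_i(g):g\in G,\ |g-v|\le3\varepsilon\}.$$
For $i$-forbidden $v$, the right side tends to zero with $\varepsilon$, by (4). Lebesgue differentiation and Fatou's lemma give $p_i(x)p_i(x+v)=0$ almost everywhere on $\mathbb R^d\times\Omega$.

Choose a countable set $S_i$ of $i$-forbidden vectors that is dense in $\{v:|v|\in\overline{D_i}\}$. Fix a sample for which, at almost every $x$, we have $\sum_i p_i(x)=1$ and $p_i(x)p_i(x+v)=0$ for all $i$ and all $v\in S_i$.

Let $P_i$ be the set of $x$ at which $i$ is the least index with $p_i(x)>0$. These measurable sets partition almost all of space, and $P_i\cap(P_i-v)$ is null for $v\in S_i$.

**Step 3: removing the exceptions.** This step follows [7, 14]. Let $C_i$ be the set of density-one points of $P_i$. The $C_i$ are disjoint and their union is conull.

If $x,y\in C_i$, then $P_i$ fills more than three quarters of small equal balls about $x$ and $y$. So $P_i\cap(P_i-v)$ has positive measure for every $v$ near $y-x$. It follows that $|y-x|\notin\overline{D_i}$.

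Let $S\subset\mathbb R^d$ be finite. Most shifts $h$ in a sufficiently small ball satisfy $S+h\subset\bigcup_iC_i$ and $(S\cap C_i)+h\subset C_i$ for all $i$. Pulling back by such a shift colours $S$ so that colour $i$ contains $S\cap C_i$ and avoids $\overline{D_i}$.

By compactness of $\{1,\dots,k\}^{\mathbb R^d}$, there is a partition of space into sets $B_i\supset C_i$ with $\operatorname{Dist}(B_i)\cap\overline{D_i}=\varnothing$. Each $B_i\setminus C_i$ is null, so $B_i$ is Lebesgue measurable. ∎

## 4. Proof of Theorem 2

Part (a) is immediate from Theorem 1. For (b), some $B_i$ has positive upper density. It realizes all large distances by [2, 12], and hence so does $A_i$.

For (c), part (a) gives $\chi_D\ge1/m_D$. Bukh [3] proved that, for $d\ge2$, $m_{\{r_1,\dots,r_k\}}\to m_1^k$ when all the ratios $r_{j+1}/r_j$ tend to infinity. Since $\chi_D$ is an integer, $\chi_D\ge m_1^{-k}$ once these ratios are large enough. Such $r_j$ can be chosen algebraically independent.

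The upper bound is a random covering argument in the style of [15]. Fix $0<\delta<m_1$. For some large $L$ there is a compact set $K\subset[0,L-2]^d$ of volume greater than $\delta L^d$ that avoids distance $1$. The distances in $K+L\mathbb Z^d$ are bounded away from $1$.

Hence, for large $n$, the union $P$ of the half-open cubes of the grid $(L/n)\mathbb Z^d$ that meet $K+L\mathbb Z^d$ still avoids distance $1$. It contains at least a proportion $\delta$ of the $n^d$ classes of cubes modulo $L\mathbb Z^d$.

Given $D=\{r_1,\dots,r_k\}$, let the *type* of $x$ be the list of classes of the cubes containing $x/r_1,\dots,x/r_k$. Take independent uniform grid shifts $v_j$ modulo $L\mathbb Z^d$. The set $\bigcap_jr_j(P+v_j)$ avoids $D$, and it contains all points of any given type with probability at least $\delta^k$.

So $M$ independent such sets fail to cover space with probability at most $n^{dk}e^{-M\delta^k}$. Therefore $F_d(k)\le dk\,\delta^{-k}\log n+1$, with $n$ independent of $k$. Let $k\to\infty$ and then $\delta\uparrow m_1$. ∎

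## 5. Proof of Theorem 3

Suppose that some colouring has no monochromatic or rainbow copy of $T$. Then "same colour" is an equivalence relation $\sim$ for which **every copy of $T$ has exactly one related pair**.

Choose $V$ containing the side lengths of $T$. The equivalence relations on $V$ with this property form a nonempty compact space. Fix a probability measure on it that is invariant and ergodic under the amenable group $V\rtimes U$.

Let $X(x)\in\ell^2(V)$ be the basis vector indexed by the first element of the class of $x$, in a fixed enumeration of $V$. Then
$$\rho(x-y):=\mathbb P(x\sim y)=\mathbb E\langle X(x),X(y)\rangle$$
is positive definite and $U$-invariant. Let $\psi$ be its continuous part. The values of $\rho$ at the three side lengths sum to $1$.

### Step 1: there are no monochromatic rays

For $y,v\in V$ with $v\ne0$,
$$\frac1N\sum_{n=1}^N\bigl(X(y+nv)-X(nv)\bigr)\longrightarrow0\quad\text{in }L^2.\tag{5}$$
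Indeed, expand the squared norm and use that $\rho$ has a limit at infinity.

Let $\{0,y_1,y_2\}\subset V$ be a copy of $T$, and consider the event that $nv\sim0$ for all $n\ge1$. On this event, (5) shows that the proportion of $n\le N$ with $y_j+nv\sim0$ tends to $1$ in probability, for both $j=1,2$. But these two proportions sum to at most $1$, so the event is null.

Thus almost surely no *ray* $\{x+nv:n\ge0\}$, $v\neq0$, lies in one class.

Let $\gamma$ be the angle given by the hypothesis. The opposite side has $\rho<1$, so one of the adjacent sides has $\rho>0$. Rescale so that this side has length $1$, and let $b$ be the length of the other adjacent side. Put $\lambda=-e^{-i\gamma}\in U$ and
$$s_j=\lambda^j\quad(j\text{ even}),\qquad s_j=b\lambda^j\quad(j\text{ odd}).$$
A path with steps $s_j,s_{j+1}$, in either order, spans a copy of $T$.

### Step 2: a parallelogram law

Write $e_p(x)=\mathbf 1[x\sim x+p]$ and $\partial_pf(x)=f(x+p)-f(x)$. Say that $p$ and $q$ *commute* if almost surely, for all $x$,
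$$e_p(x)+e_q(x+p)=e_q(x)+e_p(x+q).$$
Equivalently, $\partial_pe_q=\partial_qe_p$. Consecutive vectors $s_j,s_{j+1}$ commute, since both sides equal $1-e_{p+q}(x)$. This is the familiar height-function identity for lozenge tilings.

**Lemma 7.** If $\lambda^m\notin\mathbb R$ for $0<m<n$, then $s_j$ and $s_l$ commute whenever $|l-j|\le n$.

*Proof.* We induct on $l-j\ge2$. Put
$$t=s_j,\qquad s=s_{j+1},\qquad s'=s_{l-1},\qquad r=s_l,\qquad v=s+s'.$$
The hypothesis gives $v\ne0$. By induction, $s$ and $s'$ commute with each other and with both $t$ and $r$. Let
$$w(x)=e_t(x)+e_r(x+t)-e_r(x)-e_t(x+r).$$
Then $\partial_sw=\partial_t\partial_re_s-\partial_r\partial_te_s=0$, and likewise $\partial_{s'}w=0$. So $w$ is constant on each coset $L$ of $\mathbb Zs+\mathbb Zs'$.

We show that $w\ne0$ on $L$ forces a monochromatic ray. Exchanging $(t,s)$ with $(r,s')$ if necessary, assume $w>0$. A four-cycle cannot have exactly three related edges. Hence, for $x\in L$,
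$$e_r(x)=e_t(x+r)=0,\qquad e_t(x)+e_r(x+t)=w.\tag{6}$$
By commutation and (6), each of $e_s,e_{s'}$ takes equal values at $x$, $x+r$ and $x+r+t$. We use this repeatedly.

For $x\in L$, put $\alpha(x)=e_s(x-s)$, $\beta(x)=e_{s'}(x-s')$ and $\theta(x)=e_t(x)$. The exactly-one property and (6) give:

(i) if $\beta(x)=0$, then $x+r\sim x-s'$;

(ii) if $\alpha(x)=0$, then $x+r+t\sim x+r-s$.

We also use the following two copies of $T$:
$$T_1=\{x-s,\ x,\ x+t\},\qquad T_2=\{x+t,\ x+t+r,\ x+t+r+s'\}.$$

*Case $w=2$.* Here $x\sim x+t\sim x+t+r$, so $T_1$ and $T_2$ give $\alpha=\beta=0$ on $L$. By (ii) and (i),
$$x\sim x+t+r\sim x+r-s\sim x-v$$
for every $x\in L$. This gives a monochromatic ray.

*Case $w=1$.* By $T_1$, the values $\alpha(x),\theta(x)$ are not both $1$. If both were $0$, then
$$x-s\sim x+t\sim x+t+r\sim x+r-s,$$
contrary to (6). Similarly, by $T_2$, the values $1-\theta(x),\beta(x+s')$ are not both $1$. If both were $0$, then
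$$x+s'+r+t\sim x+t\sim x\sim x+s'+r,$$
again contrary to (6). Therefore
$$\theta(x)=\beta(x+s')=1-\alpha(x).$$
Commutation of $s,s'$ now gives $\beta(x)+\alpha(x+s)=1$ on $L$. Consequently $\alpha,\beta,\theta$ are $v$-periodic.

Assume there is no monochromatic ray. Then $\alpha(x_0)=0$ for some $x_0\in L$. If $\alpha(x_0+ms)=0$ for all $m\ge0$, then $\beta(x_0-ms')=\beta(x_0+ms)=1$ for all $m\ge0$, which gives a monochromatic ray. So some $x\in L$ has $\alpha(x)=0$ and $\alpha(x+s)=1$. At this point,
$$\beta(x)=0,\qquad\beta(x-s)=1,\qquad\theta(x)=1,\qquad\theta(x+s)=0.$$
Commutation of $t,s'$ at $x+s$ gives
$$e_{s'}(x+s+t)=\beta(x+v)+\theta(x+v)-\theta(x+s)=1.\tag{7}$$
It follows that
$$\begin{aligned}x+v&\sim x+v+t\sim x+s+t\sim x+s+t+r\sim x+t+r\\&\sim x+r-s\sim x+r-v\sim x-v-s'\sim x-2v.\end{aligned}$$
The eight links use, in order: $\theta(x+v)=1$; (7); $\theta(x+s)=0$; $\alpha(x+s)=1$; (ii); $\beta(x-s)=1$; (i) at $x-v$; and $\alpha(x+s-2v)=1$.

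The same chain holds at every $x+mv$. This gives a monochromatic ray with step $3v$, a contradiction. ∎

Suppose that $\gamma=\pi p/q$ in lowest terms with $q$ even. Then Lemma 7 applies with $n=q$, and $s_q=-1$. Commutation of $1$ and $-1$ says that $e_1(x)=e_1(x-1)$. Since $\rho(1)>0$, this contradicts Step 1.

From now on, therefore, $\gamma/\pi$ is irrational. The points $t_n=\lambda^{2n}$ commute pairwise and are equidistributed on the unit circle. They generate a dense additive subgroup $\Lambda\subset\mathbb C$.

### Step 3: asymptotic invariance

Equidistribution and Proposition 6 give, for each $x\in V$,
$$\frac1N\sum_{n=1}^N\bigl(X(x+t_n)-X(x-t_n)\bigr)\longrightarrow0\quad\text{in }L^2.\tag{8}$$
Indeed, the squared norm tends to $2\iint(\psi(u-u')-\psi(u+u'))\,du\,du'=0$, where both integrals are over the uniform measure on the circle.

Let $s=t_m$ and $t=t_n$. By rotation invariance, $-s$ and $-t$ also commute. Add the identity for $(s,t)$ at $0$ to the identity for $(-s,-t)$ at $s$. This gives
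$$e_s(t)+e_s(-t)-2e_s(0)=H_t(s)-H_t(0),$$
where $H_t(x)=\langle X(x),X(x+t)-X(x-t)\rangle$.

Multiply by $e_s(0)$ and take expectations. The left side becomes $-\mathbb P(e_s(t)\ne e_s(0))$, which equals $-\mathbb P(e_t(s)\ne e_t(0))$ by commutation. Averaging over $n$ and using (8), we obtain
$$\frac1N\sum_{n=1}^N\mathbb P\bigl(e_{t_n}(y)\ne e_{t_n}(0)\bigr)\longrightarrow0\tag{9}$$
for $y=t_m$. Translation invariance extends this to every $y\in\Lambda$.

### Step 4: there are at most three classes

Choose $m$-element sets $\Sigma_m\subset V$ shrinking to $0$, and put $Y_m(x)=\frac1m\sum_{y\in\Sigma_m}X(x+y)$. By Proposition 6,
$$\mathbb E\langle Y_m(x),Y_{m'}(x')\rangle\to\psi(x-x')\qquad(m,m'\to\infty).$$
So $Y_m(x)$ converges in $L^2$, uniformly in $x$, to a field $Y(x)$ with correlation $\psi$. In particular, $Y$ is mean-square continuous and satisfies (5) in place of $X$. Its coordinates are nonnegative and sum to at most $1$.

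The limit does not depend on the sets $\Sigma_m$. Hence inner products among the vectors $X(x),Y(y)$ are equivariant under $V\rtimes U$, and we may take $\Sigma_m\subset\Lambda$.

By (9) and equidistribution, there is a subsequence of $(t_n)$, written $t$, along which $t\to1$ and $\mathbb P(e_t(y)\ne e_t(0))\to0$ for every $y\in\Lambda$. For fixed $m$ and $y\in\Lambda$, it follows that
$$\mathbb E\bigl[e_t(0)\|Y_m(y+t)-Y_m(y)\|\bigr]\to0.$$
By approximation, continuity and the density of $\Lambda$,
$$\mathbb E\bigl[e_t(0)\|Y(y+1)-Y(y)\|\bigr]\to0\qquad(y\in V).$$
Telescoping and then applying (5) to $Y$ with $v=1$ gives
$$\mathbb E\bigl[e_t(0)\|Y(y)-Y(0)\|\bigr]\to0\qquad(y\in V).$$

Enumerate $V=\{y_1,y_2,\dots\}$ and put $Q=\sum_j2^{-j}\|Y(y_j)-Y(0)\|$. Then $\mathbb E[e_t(0)Q]\to0$, while $\mathbb Ee_t(0)=\rho(1)$. Hence $\mathbb P(Q=0)\ge\rho(1)>0$.

By ergodicity, $Y(x)=Y$ is almost surely independent of $x$. So $\psi$ is constant. Its values at the three side lengths sum to $1$, and therefore
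$$\rho(z)=\tfrac13\qquad(z\ne0).\tag{10}$$

By (10), $\frac1N\sum_{n\le N}X(x+t_n)\to Y$ in $L^2$. Thus $\kappa(x):=\langle X(x),Y\rangle$ is the $L^2$ limit of $\frac1N\sum_{n\le N}e_{t_n}(x)$. By (9), $\kappa(1)=\kappa(0)$ almost surely.

Invariance gives $\kappa(x+u)=\kappa(x)$ for all $u\in U$, so $\kappa$ is independent of $x$. By ergodicity it equals its mean, $1/3$. Every class therefore has weight $1/3$ in $Y$, so there are at most three classes.

### Step 5: a linear relation modulo 3

Label the classes by a uniformly random injection into $\mathbb F_3$. This gives an invariant random function $c:V\to\mathbb F_3$. Put
$$Z=e^{2\pi ic/3},\qquad g_p(x)=Z(x+p)/Z(x).$$
By (10), the random variables $Z(x)$ are orthonormal.

Let $t=t_n$. The pairs $\{g_1(0),g_t(1)\}$ and $\{g_t(0),g_1(t)\}$ of cube roots of unity have the same product. By commutation, they have the same number of entries equal to $1$. So they are equal as multisets, and
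$$g_1(t)-g_1(0)=g_t(1)-g_t(0).$$
By orthonormality, the average of the right side over $n\le N$ tends to zero in $L^2$.

Define $\varepsilon(t)=\mathbb P(\partial_1\partial_tc(0)\ne0)$. Then $\operatorname{Re}\mathbb E\,g_1(t)\overline{g_1(0)}=1-\frac32\varepsilon(t)$. We conclude that
$$\inf_{n\ge1}\varepsilon(t_n)=0.\tag{11}$$

### Step 6: the linear relation forces a period

Let $\Gamma$ be the abelian group with generators $x_m,y_m$ for $-1\le m\le3$, and relations
$$y_{m+1}-2y_m=x_m-2x_{m+1}\qquad(-1\le m\le2).\tag{12}$$
In the group algebra $\mathbb F_3[\Gamma]$, let $I$ be the ideal generated by
$$([x_m]-1)([x_{m+1}]-1),\qquad([y_m]-1)([y_{m+1}]-1)\qquad(-1\le m\le2).$$

**Lemma 8.** There is an integer $M\ge1$ with $[M(x_2-x_0)]-1\in I$.

*Proof.* For a prime ideal $\mathfrak p\supset I$, let $W$ be the subgroup $\{g:[g]-1\in\mathfrak p\}$. Work in $(\Gamma/W)\otimes\mathbb Q$. There, one of any two consecutive $x_m$ vanishes, and the same holds for the $y_m$.

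Suppose that $x_m$ and $y_m$ are both nonzero, where $m\in\{0,2\}$. Their neighbours vanish, so (12) gives $y_m=-2x_m$ and $x_m=-2y_m$. This is impossible.

If $x_0\ne0$, then $x_1=y_0=0$, so (12) gives $y_1=x_0\ne0$. Hence $y_2=0$, and (12) gives $x_2=y_1=x_0$. If $x_2\ne0$, then $x_1=y_2=0$, so $y_1=x_2\neq0$. Hence $y_0=0$ and $x_0=y_1=x_2$. In all cases $x_0=x_2$.

Thus a positive multiple of $x_2-x_0$ lies in $W$. The ring is Noetherian, so there are finitely many minimal primes over $I$. A single $M'\geq1$ therefore makes $[M'(x_2-x_0)]-1$ nilpotent modulo $I$. Raising this element to a large power of $3$ proves the lemma. ∎

Write $[M(x_2-x_0)]-1$ as a sum of $K$ signed translates of the generators of $I$. The integers $M$ and $K$ are absolute constants.

For $t\in U$, put $u=(1-2t)/(t-2)\in U$. The assignments $x_m\mapsto t^m$ and $y_m\mapsto ut^m$ respect (12), so they define a homomorphism $\Phi:\Gamma\to V$.

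Apply the linear map $[g]\mapsto c(\Phi(g))$ to our identity. Each of the $K$ terms becomes $\pm\partial_v\partial_{vt}c(z)$ for some $v\in U$ and $z\in V$. By invariance, each is nonzero with probability $\varepsilon(t)$. Therefore
$$\mathbb P\bigl(c(M(t^2-1))\ne c(0)\bigr)\le K\varepsilon(t).$$
For $t=t_n$ with $n\ge1$, the left side is $2/3$, by (10). This contradicts (11) and proves Theorem 3. ∎

## 6. Proof of Corollary 4

We use [10, Theorem 1]: a two-colouring of the plane has a monochromatic, possibly degenerate, triangle with sides $a,b,c$ if and only if it has a monochromatic equilateral triangle of side $a$, $b$ or $c$. After scaling, a counterexample therefore avoids all triangles with sides in $\{1,b\}$, for some $0<b<1$.

Take an invariant random $\pm1$ colouring of a field $V\ni b$ with the same property. Its correlation is $-1/3$ at distances $1$ and $b$. By (3),
$$\int\bigl(J_0(\tau)+J_0(b\tau)\bigr)\,d\eta(\tau)=-\tfrac23$$
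for a positive measure $\eta$ of mass at most $1$. Shkredov [18] used this kind of Bessel argument for measurable colourings.

The first two local minima of $J_0$ are $-0.4027\ldots$ and $-0.2497\ldots$, and the later ones are larger. Also $J_0(3)=-0.2600\ldots$ and $J_0(4.8)=-0.2404\ldots$. So on $[0,\infty)$ we have $J_0>-0.403$ everywhere and $J_0>-0.261$ outside $(3,4.8)$. Since $0.403+0.261<2/3$, some $\tau$ has both $\tau$ and $b\tau$ in $(3,4.8)$. Hence $b>5/8$.

The avoided triangles with sides $(1,1,b)$ and $(b,b,1)$ are now both non-degenerate. By Theorem 3, their base angles $\gamma,\gamma'$ are rational multiples of $\pi$. Thus $b=2\cos\gamma$ and $1/b=2\cos\gamma'$ are algebraic integers whose conjugates all lie in $[-2,2]$.

Consequently $\sigma=(b-1/b)^2$ is an algebraic integer whose conjugates all lie in $[0,9/4]$. On this interval $|x(x-1)(x-2)|<1$. Taking the norm forces $\sigma\in\{0,1,2\}$. But $5/8<b<1$ gives $0<\sigma<1$, a contradiction. ∎

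## References

1. G. Ambrus, A. Csiszárik, M. Matolcsi, D. Varga, P. Zsámboki, *The density of planar sets avoiding unit distances*, Math. Program. 207 (2024).
2. J. Bourgain, *A Szemerédi type theorem for sets of positive density in $\mathbb R^k$*, Israel J. Math. 54 (1986).
3. B. Bukh, *Measurable sets with excluded distances*, Geom. Funct. Anal. 18 (2008).
4. H. T. Croft, *Incidence incidents*, Eureka 30 (1967).
5. M. M. Crum, *On positive-definite functions*, Proc. London Math. Soc. (3) 6 (1956).
6. J. Davies, *Odd distances in colourings of the plane*, Geom. Funct. Anal. 34 (2024).
7. J. Davies, *Measurable obstructions for unmeasurable colourings*, arXiv:2610.12301.
8. J. Davies, R. McCarty, M. Pilipczuk, *Prime and polynomial distances in colourings of the plane*, arXiv preprint (2023).
9. P. Erdős, *Problems and results in combinatorial geometry*, Ann. New York Acad. Sci. 440 (1985).
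10. P. Erdős, R. L. Graham, P. Montgomery, B. L. Rothschild, J. Spencer, E. G. Straus, *Euclidean Ramsey theorems III*, in Infinite and Finite Sets, North-Holland, 1975.
11. Fang, Ge, Shu, Xu, Xu, Yang, *Canonical Ramsey: triangles, rectangles and beyond*, preprint.
12. H. Furstenberg, Y. Katznelson, B. Weiss, *Ergodic theory and configurations in sets of positive density*, in Mathematics of Ramsey Theory, Springer, 1990.
13. P. Gehér, A. Sagdeev, G. Tóth, *Canonical theorems in geometric Ramsey theory*, Combinatorial Theory 5(4) (2025).
14. M. Koshelev, A. Kupavskii, V. Voronov, *Ordinary and measurable colorings of Euclidean three-space*, arXiv:2610.18907.
15. R. J. McEliece, E. C. Posner, *Hide and seek, data storage, and entropy*, Ann. Math. Statist. 42 (1971).
16. OpenAI, *The Euclidean plane is not five-colorable*, preprint, 23 September 2026, github.com/openai/math.
17. T. Rauch-Müller, A. Sagdeev, *Monochromatic or rainbow triangles in the triangular lattice*, arXiv:2611.13066.
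18. I. D. Shkredov, *On some problems of Euclidean Ramsey theory*, arXiv:1507.02727.
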